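\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=0.9in,right=0.9in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\dd}{\,{\rm d}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Ec}{\mathcal E}
\newcommand{\fin}{f^{\rm in}}
\newcommand{\one}{\mathbf 1}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}{Remark}

\title[Hydrodynamic limit of the wave kinetic equation]{The Fractional Porous Medium Limit of the Cubic NLS Wave Kinetic Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

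\begin{document}

\begin{abstract}
We determine the hydrodynamic limit of the spatially inhomogeneous kinetic wave equation of the three dimensional cubic Schr\"odinger equation, for solutions with a Rayleigh-Jeans tail. In the scaling in which the Boltzmann equation leads to the Euler system, the solutions converge to local equilibria $(|k|^2+\rho(t,x)^2)^{-1}$ governed by the fractional porous medium equation $\partial_t\rho+\kappa\sqrt{-\Delta}\,\rho^2=0$, where $\kappa>0$ is a universal constant. We impose no symmetry, smallness or frequency cutoff. For every nonnegative datum in our class that is smooth in space, either the solutions become unbounded in vanishing time as the Knudsen number tends to zero, or they are global and the limit holds, up to an explicit initial layer, uniformly for all times. The second alternative holds for all smooth nonsingular local equilibria in the class, of any amplitude, and for their small perturbations. As a step, we prove that every bounded nonnegative solution of the homogeneous equation relaxes exponentially to a nonsingular equilibrium. To our knowledge, this is the first hydrodynamic limit for this equation.
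\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this article we identify the macroscopic law obeyed by the four-wave kinetic equation of the cubic nonlinear Schr\"odinger equation (NLS) in three dimensions, in the limit of frequent collisions. Deng and Hani ask in \cite[Section 1.5.3]{DH} whether the spatially inhomogeneous equation has any analogue of the fluid limits of the Boltzmann equation, and describe its asymptotic behaviour as a major open direction. We answer this question for solutions with a Rayleigh-Jeans tail. A limit exists, and it is a single nonlocal, dissipative equation for the chemical potential. We also show that the only obstruction to the limit is the loss of boundedness in the homogeneous equation.

\subsection{Background of Wave Turbulence Theory}
Wave kinetic equations play for weakly interacting random waves the role that the Boltzmann equation plays for dilute gases, see \cite{Naz}. For gases, the passage from microscopic to macroscopic laws has two steps: from particles to a kinetic equation, and from the kinetic equation to fluid mechanics. For the cubic NLS, the first step was carried out in the homogeneous setting in \cite{DH23,DH}. The second step is well understood for gases \cite{Caf,SR}, where it rests on the rapid decay of Maxwellians. The equilibria of the wave equation have infinite mass and energy, so the usual moment closure is not available even formally.

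\subsection{The inhomogeneous kinetic wave equation}
Let $\T^3=(\R/2\pi\mathbb Z)^3$ and let $0<\eps\le1$ be the Knudsen number. We consider
\begin{equation}\label{eq:WKE}
\partial_tf+k\cdot\nabla_xf=\frac1\eps\,\Cc(f),\qquad f|_{t=0}=\fin,\qquad (x,k)\in\T^3\times\R^3,
\end{equation}
where
\[
\Cc(f)(k)=\int q(f)\dd\sigma,\qquad q(f)=f_1f_2f_3+f_0f_1f_2-f_0f_1f_3-f_0f_2f_3,\qquad {\rm d}\sigma=\delta(u\cdot v)\dd u\dd v .
\]
Here $u,v\in\R^3$ and $f_i=f(k_i)$, with $k_0=k$, $k_1=k+u$, $k_2=k+v$, $k_3=k+u+v$. Thus resonant quadruples are rectangles, and ${\rm d}\sigma\dd k$ is invariant under the eight symmetries of a labelled rectangle. The Rayleigh-Jeans (RJ) equilibria of unit temperature are
\[
n_\mu(k)=\frac1{|k|^2+\mu},\quad\mu\ge0,\qquad\text{and we put}\quad n(k)=\frac1{|k|^2+1}.
\]
They are called nonsingular if $\mu>0$. A subscript on $n$ always refers to $\mu$, never to a vertex.

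\subsection{The setting}
We work in the affine space $n+X$, where
\[
X=\{F:\ \|F\|_X:=\|F/n\|_{L^2(\R^3)}<\infty\}\subset L^1(\R^3),\qquad X^s=H^s(\T^3;X).
\]
This is the space used by Escobedo and Menegaki \cite{EM26}, without their isotropy assumption. It contains $n_\mu$ for every $\mu>0$. Its elements have infinite mass, but a finite \emph{mass deficit}
\begin{equation}\label{eq:rho}
\rho[f]=\frac1{2\pi^2}\int_{\R^3}(n_0-f)\dd k,\qquad\text{and}\qquad\rho[n_\mu]=\sqrt\mu .
\end{equation}
We show in Section \ref{sec:LWP} that $\Cc$ is a continuous cubic polynomial from $n+X$ to $X$. Hence \eqref{eq:WKE} has a unique maximal solution $f^\eps\in n+C([0,T_\eps);X^s)$ when $s\ge2$, and the homogeneous equation $\partial_\tau f=\Cc(f)$ defines a local flow $\Phi_\tau$ on $n+X$. Let
\[
\Bc=\big\{f\in n+X:\ f\ge0\text{ and }\|\Phi_\tau f-n\|_X\text{ is bounded on the forward lifespan}\big\}.
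\]
Finally, $L_\mu$ denotes the linearisation of $\Cc$ at $n_\mu$, acting on relative perturbations, see \eqref{eq:L}. For every $\mu\ge0$ it is bounded, self-adjoint and nonpositive on $L^2(\R^3)$.

\subsection{Main results}
The transport coefficient comes from a scale-invariant problem at the \emph{singular} equilibrium.

\begin{proposition}[The transport coefficient]\label{prop:cell}
For every $\eta\in\R^3$ there is a unique $z_\eta\in L^2(\R^3;\mathbb C)$ with
\begin{equation}\label{eq:cell}
i(\eta\cdot k)(n_0+z_\eta)=L_0z_\eta\qquad\text{a.e. in }\R^3.
\end{equation}
There is a constant $\kappa>0$ such that $\langle-L_0z_\eta,z_\eta\rangle=2\pi^2\kappa|\eta|$ for all $\eta$.
\end{proposition}

Our first theorem describes the fast dynamics, for data of any size.

\begin{theorem}[Relaxation of bounded solutions]\label{thm:hom}
There is $\lambda>0$ with the following property. If $f\in\Bc$, then $\rho[f]>0$, the solution $\Phi_\tau f$ is global, and
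\[
\|\Phi_\tau f-n_{\rho[f]^2}\|_X\le C_f\,e^{-\lambda\tau/2}\qquad\text{for all }\tau\ge0,
\]
with $C_f$ locally bounded on $\Bc$. The set $\Bc$ is open among the nonnegative elements of $n+X$, and contains $n_\mu$ for every $\mu>0$.
\end{theorem}

The slow dynamics is governed by
\begin{equation}\label{eq:PME}
\partial_t\rho+\kappa\Lambda(\rho^2)=0\quad\text{on }\T^3,\qquad\Lambda=\sqrt{-\Delta_x}.
\end{equation}
Smooth positive data give a unique global smooth positive solution of \eqref{eq:PME}, see Proposition \ref{prop:PME}. Our main result is the following.

\begin{theorem}[Hydrodynamic limit]\label{thm:main}
Let $0\le\fin\in n+C^\infty(\T^3;X)$, let $\rho^{\rm in}(x)=\rho[\fin(x,\cdot)]$, and let $s\ge3$ be an integer.
\begin{itemize}
\item[(a)] Suppose that $\fin(x,\cdot)\in\Bc$ for every $x$, so that $\rho^{\rm in}>0$. Let $\rho$ solve \eqref{eq:PME} with datum $\rho^{\rm in}$. Then there is $\eps_0>0$ such that $f^\eps$ is global and nonnegative for $\eps\le\eps_0$, and
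\begin{equation}\label{eq:limit}
\lim_{\eps\to0}\ \sup_{t\ge0}\big\|f^\eps(t)-n_{\rho(t)^2}-F^{\rm lay}(t/\eps)\big\|_{X^s}=0 .
\end{equation}
The initial layer $F^{\rm lay}(\tau)=\Phi_\tau\fin-n_{(\rho^{\rm in})^2}$ has zero integral in $k$ and decays exponentially in $X^s$. In particular $\rho[f^\eps]\to\rho$ in $L^\infty([0,\infty);H^s)$. Moreover, if $\rho_\infty$ is the average of $\rho^{\rm in}$, then
\begin{equation}\label{eq:decay}
\|f^\eps(t)-n_{\rho_\infty^2}\|_{X^s}\le Ce^{-ct}\qquad\text{for all }t\ge0,
\end{equation}
with $C,c>0$ independent of $\eps\le\eps_0$.
\item[(b)] Suppose that $\fin(x,\cdot)\notin\Bc$ for some $x$. This is the case if $\min\rho^{\rm in}\le0$. Then, for every $t_*>0$,
\[
\lim_{\eps\to0}\ \sup_{0\le t<\min(t_*,T_\eps)}\|f^\eps(t)-n\|_{L^\infty(\T^3;X)}=\infty .
\]
\end{itemize}
\end{theorem}

So any family $f^\eps$ that stays bounded for a short time is global for small $\eps$ and follows \eqref{eq:PME} forever. We record two statements whose hypotheses do not involve $\Bc$.

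\begin{corollary}\label{cor:main}
Let $s\ge3$ be an integer.
\begin{itemize}
\item[(i)] Let $\rho^{\rm in}$ be any smooth positive function and $\fin=(|k|^2+\rho^{\rm in}(x)^2)^{-1}$. Then $f^\eps$ is global for small $\eps$, and $\sup_{t\ge0}\|f^\eps(t)-n_{\rho(t)^2}\|_{X^s}\to0$.
\item[(ii)] For every $\mu>0$ there are $\delta,c,C>0$ such that the following holds for all $\eps\in(0,1]$. If $\|\fin-n_\mu\|_{X^s}\le\delta$ and $\iint(\fin-n_\mu)\dd k\dd x=0$, then $f^\eps$ is global and
$\|f^\eps(t)-n_\mu\|_{X^s}\le Ce^{-ct}\|\fin-n_\mu\|_{X^s}$.
\end{itemize}
\end{corollary}

\begin{remark}[On temperature and drift]
A general equilibrium $T/(|k-U|^2+\mu)$ belongs to $n+X$ only if $T=1$ and $U=0$. These parameters are fixed by the tail, which leaves one hydrodynamic field. Other constant values are reached by a Galilean transformation and by the substitution $f=T\tilde f$, which replaces $\eps$ by $\eps/T^2$. Thus $\kappa$ depends neither on the temperature nor on the strength of the interaction. We do not treat tails that vary with $x$.
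\end{remark}

\begin{remark}[On dissipation]
The relative entropy $H_m$ defined in \eqref{eq:H} satisfies, along \eqref{eq:PME},
\[
\frac{\rm d}{{\rm d}t}\int_{\T^3}H_m(n_{\rho^2})\dd x=-2\pi^2\kappa\,\|\Lambda^{1/2}(\rho^2)\|_{L^2}^2 .
\]
In contrast with the Euler limit of a gas, smooth solutions of the limit equation produce entropy.
\end{remark}

\begin{remark}[On condensation]
The condition $\rho[f]<0$ means that $f$ has more mass than any $n_\mu$. Theorem \ref{thm:hom} shows, without symmetry, that the corresponding solution cannot remain bounded. We do not decide whether the growth takes place in finite or infinite time.
\end{remark}

\subsection{Difficulties and strategy of the proof}
The first obstacle is that $k\cdot\nabla_xn_{\mu(x)}$ does not belong to $X$, so the first term of the Hilbert expansion cannot be formed. The reason is that at frequencies $|k|\sim1/\eps$ transport is as fast as collisions. These frequencies contribute only $O(\sqrt\eps)$ to the norm of the solution, yet they determine the limit equation. The second obstacle is that the mass flux $\int kF\dd k$ is not a bounded functional on $X$, so the local conservation law cannot be used as it stands. Finally, the angular reduction behind the estimates of \cite{EM26} is lost, because transport destroys isotropy.

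\subsubsection{Strategy of the proof}
\begin{itemize}
\item The Dirichlet form of $L_\mu$ dominates a sum of hard-sphere Boltzmann forms at dyadic temperatures. A discrete Hardy inequality turns this into a spectral gap (cf.\ Proposition \ref{prop:gap}).
\item The nonlinear terms are bounded on $X$, and small on functions supported in sets of small measure (cf.\ Proposition \ref{prop:multi}). Together with entropy dissipation this gives Theorem \ref{thm:hom}.
\item We correct the local equilibrium at $|k|\sim1/\eps$ using \eqref{eq:cell}. The mass of the residual vanishes to leading order precisely when \eqref{eq:PME} holds (cf.\ Proposition \ref{prop:res}).
\item We modulate the chemical potential by the mass in the ball $|k|\le1/\eps$. With this radius, the transport flux inside the ball and the collisional flux through its boundary are both controlled by the dissipation. This gives a stability estimate uniform in $\eps$ and in time (cf.\ Proposition \ref{prop:stab}).
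\end{itemize}

\subsubsection{Relation to previous results}
The closest work is \cite{EM26}, which proves exponential stability of $n_\mu$ under small, isotropic, spatially homogeneous perturbations. We take from it the functional setting, the bound on the collision frequency, the use of dilations and the proof of positivity. Stability with a frequency cutoff is due to Menegaki \cite{Men}. See \cite{GIT} for local theory with faster decay, and \cite{EV,EM24} for condensation of isotropic solutions. For the inhomogeneous equation, global solutions near vacuum were constructed in \cite{Amp,AMPT,AL}.

Fractional diffusion limits for linear kinetic equations with heavy-tailed equilibria were established by Mellet, Mischler and Mouhot \cite{MMM}. Correctors that retain the transport term appear in \cite{BMP}, and transport coefficients are expressed through a rescaled problem at large velocities in \cite{BoM}. Our corrector follows these ideas. For phonons in the FPUT chain, a fractional heat equation was derived from the linearised equation in \cite{MM}, nonlinear limits are discussed formally in \cite{GLM}, and Menegaki and Xiang \cite{MX} prove inhomogeneous stability for small perturbations orthogonal to the collision kernel. Equation \eqref{eq:PME} is studied in \cite{PQRV,VPQR}, and is derived from a stochastic particle system in \cite{CPG}.

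Our stability argument adapts tools from the theory of the Boltzmann equation: approximate solutions \cite{Caf}, the decomposition around a nonlinear local equilibrium \cite{LYY}, and compensating functionals \cite{Kaw,Guo}. Theorem \ref{thm:hom} is a conditional result in the spirit of \cite{DV}.

\subsection{Organisation of the article}
Section \ref{sec:lin} treats the linear operator, and Section \ref{sec:LWP} the nonlinear terms and the local theory. Theorem \ref{thm:hom} is proved in Section \ref{sec:hom}. In Section \ref{sec:app} we solve \eqref{eq:PME} and \eqref{eq:cell} and build the approximate solution. Section \ref{sec:GWP} contains the stability estimate and the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:main}.

\subsection{Notation}
The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ without subscript refer to $L^2(\R^3,{\rm d}k)$. The signs $\lesssim$ and $\sim$ hide constants that never depend on $\eps$. We put $\iota_0=\iota_3=1$, $\iota_1=\iota_2=-1$, and
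\[
[\phi]=\sum_{i=0}^3\iota_i\phi(k_i),\qquad N_\mu=\prod_{i=0}^3n_\mu(k_i),\qquad N=\prod_{i=0}^3n(k_i),\qquad w_i=1+|k_i|^2 .
\]
Resonance gives $w_0+w_3=w_1+w_2$. For $\mu>0$, $\Pi_\mu$ is the orthogonal projection onto the span of $n_\mu$.

\section{Properties of the linear operator $L_\mu$}\label{sec:lin}

\subsection{Boundedness and the singular limit}
For $\mu\ge0$ we define
\begin{equation}\label{eq:L}
L_\mu=-B_\mu^*B_\mu,\qquad B_\mu h=\tfrac12N_\mu^{1/2}\,[h/n_\mu]\in L^2({\rm d}\sigma\dd k).
\end{equation}

\begin{lemma}\label{lem:L}
The collision frequency $\nu_\mu(k)=n_\mu(k)^{-2}\int N_\mu\dd\sigma$ and the norm of $L_\mu$ on $L^2(\R^3)$ are bounded uniformly in $\mu\ge0$ and $k\neq0$. Moreover $L_\mu\to L_0$ strongly as $\mu\to0$.
\end{lemma}

\begin{proof}
Let $\omega_i=|k_i|^2$. Since $n_\mu$ is radial, the classical angular integration (see \cite{EV}) replaces ${\rm d}\sigma$ by $2\pi^2\min_{0\le i\le3}\sqrt{\omega_i/\omega_0}\dd\omega_1\dd\omega_2$. Put $y_i=(\omega_i+\mu)/(\omega_0+\mu)$, so that $y_3=y_1+y_2-1$ and $\min_i\omega_i/\omega_0\le\min_iy_i$. Then
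\[
\nu_\mu(k)\le2\pi^2\iint_{y_1,y_2,y_3>0}\frac{\min(1,\sqrt{y_1},\sqrt{y_2},\sqrt{y_3})}{y_1y_2y_3}\dd y_1\dd y_2=\nu_0 .
\]
This constant is finite. Indeed, by symmetry let $y_1\le y_2$, so that $y_2\ge1/2$. The integrand is $O((y_1y_3)^{-3/4})$ for $y_2\le2$, and $O(\min(y_1^{-1/2},y_1^{-1})y_2^{-2})$ for $y_2\ge2$.

Let $\beta_\mu=N_\mu^{1/2}/n_\mu(k)$. The operator $B_\mu$ is the map $h\mapsto\beta_\mu h(k)$, of norm at most $\nu_0^{1/2}$, followed by a fixed linear combination of four isometries. This gives the uniform bound.

For $k\ne0$ we have $\beta_\mu\to\beta_0$ $\sigma$-a.e., and $\nu_\mu(k)\to\nu_0$ by monotone convergence. Hence $\|\beta_\mu-\beta_0\|_{L^2({\rm d}\sigma)}\to0$ pointwise and boundedly in $k$. By Cauchy-Schwarz and dominated convergence, both $h\mapsto\beta_\mu h$ and its adjoint $\Theta\mapsto\int\beta_\mu\Theta\dd\sigma$ converge strongly. Therefore so does $L_\mu$.
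\end{proof}

The operators $L_\mu$ commute with complex conjugation and with orthogonal transformations of $k$. The dilation $S_\ell h(k)=\ell^2h(\ell k)$ satisfies
\begin{equation}\label{eq:scale}
\|S_\ell h\|=\ell^{1/2}\|h\|,\qquad S_\ell n_{\ell^2\mu}=n_\mu,\qquad L_\mu S_\ell=S_\ell L_{\ell^2\mu},\qquad\Cc(S_\ell f)=S_\ell\Cc(f).
\end{equation}

\subsection{Spectral gap without isotropy}
Let $\mathcal P$ be the span of $1$, $|k|^2$ and the components of $k$. If $k_0$ and $k_3$ are fixed, then $\sigma$ induces on $k_1$ the area measure of the sphere with diameter $[k_0,k_3]$, divided by $|k_0-k_3|$. So ${\rm d}\sigma\dd k$ is, up to a constant, the collision measure of hard spheres. We use the spectral gap of the linearised hard-sphere Boltzmann operator \cite{BaM}: for $M=e^{-|k|^2}$ and $\phi\in L^2((1+|k|)M\dd k)$,
\begin{equation}\label{eq:HS}
\iint M(k_0)M(k_3)\,|[\phi]|^2\dd\sigma\dd k\gtrsim\min_{p\in\mathcal P}\int M|\phi-p|^2\dd k .
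\end{equation}

\begin{proposition}\label{prop:gap}
There is $\lambda>0$ such that, for all $h\in L^2(\R^3)$ and $\mu>0$,
\[
\langle-L_\mu h,h\rangle\ge\lambda\|h-\Pi_\mu h\|^2,\qquad\langle-L_0h,h\rangle\ge\lambda\|h\|^2 .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:scale} it suffices to prove the first inequality for $\mu=1$. The second then follows from Lemma \ref{lem:L}, because $n_\mu/\|n_\mu\|\rightharpoonup0$ as $\mu\to0$.

Let $\phi=h/n$. For $R\in\{1,2,4,\dots\}$ let $M_R=e^{-|k|^2/R^2}$, let $p_R=\alpha_R+\beta_R\cdot k+\gamma_R|k|^2$ be the projection of $\phi$ on $\mathcal P$ in $L^2(M_R\dd k)$, and put $e_R=R^{-4}\int M_R|\phi-p_R|^2\dd k$. Since $|k_i|^2\le|k_0|^2+|k_3|^2$ for each $i$,
\[
\sum_RR^{-8}M_R(k_0)M_R(k_3)\lesssim(1+|k_0|^2+|k_3|^2)^{-4}\le N .
\]
Under dilation the two sides of \eqref{eq:HS} scale like $R^7$ and $R^3$. Summing over $R$ gives
\begin{equation}\label{eq:sum}
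\sum_Re_R\lesssim\iint N|[\phi]|^2\dd\sigma\dd k=4\langle-L_1h,h\rangle .
\end{equation}

For $p=\alpha+\beta\cdot k+\gamma|k|^2$ we have $R^{-4}\int_{|k|\le R}|p|^2\sim R^{-1}|\alpha|^2+R|\beta|^2+R^3|\gamma|^2$. For $p=p_R$ this is $O(\|h\|^2)$, as $R^{-4}M_R\lesssim n^2$. Hence $\beta_R,\gamma_R\to0$. For $p=p_{2R}-p_R$ it is $O(d_R^2)$, where $d_R^2=e_R+e_{2R}$. We sum the increments of $\beta,\gamma$ from infinity and those of $\alpha$ from $R=1$:
\[
R^{-1/2}|\alpha_R-\alpha_1|+R^{1/2}|\beta_R|+R^{3/2}|\gamma_R|\lesssim\sum_{R'}\min\Big(\frac R{R'},\frac{R'}R\Big)^{1/2}d_{R'} .
\]
Young's inequality for sequences now yields
\[
\|h-\alpha_1n\|^2\lesssim\sum_RR^{-4}\int_{|k|\le R}\big(|\phi-p_R|^2+|p_R-\alpha_1|^2\big)\dd k\lesssim\sum_Re_R ,
\]
and \eqref{eq:sum} concludes the proof.
\end{proof}

\section{Nonlinear Local Well-Posedness}\label{sec:LWP}

Let $f=n(1+g)$. We have $q(f)=\sum_i\iota_i\prod_{j\ne i}f_j$ and $\sum_i\iota_iw_i=0$, so
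\begin{equation}\label{eq:exp}
w_0\,q(f)=\sum_Sc_S\prod_{j\in S}g(k_j),\qquad c_S=w_0N\sum_{i\notin S}\iota_iw_i=-w_0N\sum_{j\in S}\iota_jw_j ,
\end{equation}
where $S$ runs over the subsets of $\{0,1,2,3\}$ with one, two or three elements.

\begin{proposition}\label{prop:multi}
For functions $g^j\in L^2(\R^3)$, $j\in S$, let $I_S(k)=\int|c_S|\prod_{j\in S}|g^j(k_j)|\dd\sigma$. Then
\[
\|I_S\|\lesssim\prod_{j\in S}\|g^j\| .
\]
If $|S|\ge2$ and all the $g^j$ vanish outside a set $E$ with $|E|\le1$, the right-hand side may be multiplied by $|E|^{1/6}$.
\end{proposition}

We need two lemmas.

\begin{lemma}\label{lem:ker}
For fixed $k_0$ and $l\in\{1,2,3\}$, let $\mathcal K_l(k_0,k_l)$ be the density of $k_l$ under the measure $N\dd\sigma$. Then
\[
(w_0+\iota_lw_l)^2\,\mathcal K_l\lesssim1,\qquad w_0^2\,\mathcal K_l\lesssim1+|k_0-k_l|^{-1}.
\]
\end{lemma}

\begin{proof}
Let $l=1$; the case $l=2$ is symmetric. Put $A_i=1+(k_i\cdot u/|u|)^2$ for $i=0,1$, so that $A_1-A_0=w_1-w_0$. Integration over the plane $v\perp u$ gives
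\[
\mathcal K_1=\frac{\pi}{w_0w_1|u|}\int_0^\infty\frac{{\rm d}y}{(A_0+y)(A_1+y)}=\frac\pi{w_0w_1|u|}\,\frac{\log(A_1/A_0)}{A_1-A_0}.
\]
Both bounds follow from $|\log(A_1/A_0)|\le\min(|u|,|A_1-A_0|)$ and $w_0/w_1\le1+|A_1-A_0|$.

Let $l=3$, and let $\Sigma$ be the sphere with diameter $[k_0,k_3]$, of length $d$. The part of $\Sigma$ in a ball of radius $r$ has area $\lesssim\min(r,d)^2\le rd$. The layer-cake formula then gives $\int_\Sigma n\lesssim d$. Since $(w_1w_2)^{-1}=(w_1^{-1}+w_2^{-1})/(w_0+w_3)$, we obtain $\mathcal K_3\lesssim(w_0w_3(w_0+w_3))^{-1}$, which implies both bounds.
\end{proof}

\begin{lemma}\label{lem:pair}
Let $F=n|g|$, $F'=n|g'|$, and let $j,l\in\{1,2,3\}$ be distinct. Then
\[
\sup_k\int F(k_j)F'(k_l)\dd\sigma\lesssim\|g\|\,\|g'\| ,
\]
with an additional factor $|E|^{1/6}$ if $g$ and $g'$ vanish outside $E$.
\end{lemma}

\begin{proof}
By symmetry we may take $j=1$. Write $u=r\theta$ with $\theta\in\mathbb S^2$. For fixed $u$, the point $k_l$ runs over a plane orthogonal to $\theta$. So the integral is at most
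\[
\int_{\mathbb S^2}\Big(\int_0^\infty F(k+r\theta)\,r\dd r\Big)\,\mathcal MF'(\theta)\dd\theta,\qquad\mathcal MF'(\theta)=\sup_{t\in\R}\int_{y\cdot\theta=t}F' .
\]
The integrals of $n^2$ along lines are uniformly bounded. By Cauchy-Schwarz, the first factor therefore has norm $O(\|g\|)$ in $L^2(\mathbb S^2)$.

For the second factor we use an elementary bound of the type proved in \cite{OS}. If $F'\in C_c^\infty$, the Fourier slice formula gives $\mathcal MF'(\theta)\lesssim\int_\R|\widehat{F'}(r\theta)|\dd r$. Splitting at $|r|=r_0$ and using Plancherel,
\[
\|\mathcal MF'\|_{L^2(\mathbb S^2)}\lesssim\inf_{r_0>0}\big(r_0\|F'\|_{L^1}+r_0^{-1/2}\|F'\|\big)\lesssim\|F'\|_{L^1}^{1/3}\|F'\|^{2/3}.
\]
The resulting bound on the original integral extends to all $0\le F'\in L^1\cap L^2$ by Fatou's lemma. It remains to note that $\|F'\|\le\|g'\|$ and $\|F'\|_{L^1}\le\min(\|n\|,|E|^{1/2})\|g'\|$.
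\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:multi}]
\underline{Case 1: $|S|\le2$.} By Cauchy-Schwarz,
\[
I_S^2\le\Big(\int w_0^2N\dd\sigma\Big)\int N\Big(\sum_{j\in S}\iota_jw_j\Big)^2\prod_{j\in S}|g^j(k_j)|^2\dd\sigma .
\]
The first factor is $\nu_1(k)\le\nu_0$. We integrate the second in $k$ and relabel the vertices so that $0\in S$. The claim follows from Lemma \ref{lem:L} if $|S|=1$, and from the first bound of Lemma \ref{lem:ker} if $|S|=2$. When $|S|=2$ and the $g^j$ vanish outside $E$, we may insert $\one_E(k_l)$ in the first factor, for some $l\in S\setminus\{0\}$. The second bound of Lemma \ref{lem:ker} makes that factor $O(|E|^{2/3})$.

\underline{Case 2: $|S|=3$.} Now $|c_S|=w_0\prod_{j\in S}w_j^{-1}$. If $0\in S$, then $|g^0(k)|$ factors out and Lemma \ref{lem:pair} applies. If $S=\{1,2,3\}$, we use $w_0\le w_1+w_2$. By symmetry it suffices to bound $\int|g^1(k_1)|F^2(k_2)F^3(k_3)\dd\sigma$, where $F^j=n|g^j|$. By Cauchy-Schwarz, the square of its $L^2$ norm is at most
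\[
\Big(\sup_k\int F^2(k_2)F^3(k_3)\dd\sigma\Big)\iint|g^1(k_1)|^2F^2(k_2)F^3(k_3)\dd\sigma\dd k .
\]
We relabel the last integral so that $k_1$ is the base point, and apply Lemma \ref{lem:pair} to both factors.
\end{proof}

Thus, for $f\in n+X$, the collision integral converges absolutely for a.e.\ $k$, and $\Cc:n+X\to X$ is a continuous cubic polynomial. If $n\psi\in L^2$, Fubini's theorem and the symmetries give
\begin{equation}\label{eq:weak}
\int\Cc(f)\psi\dd k=\frac14\iint q(f)[\psi]\dd\sigma\dd k,\qquad\text{and in particular}\qquad\int\Cc(f)\dd k=0 .
\end{equation}
The terms with $|S|=1$ in \eqref{eq:exp} integrate to $L_1g$. By \eqref{eq:scale}, for every $\mu>0$,
\begin{equation}\label{eq:taylor}
\Cc(n_\mu+F)=\Lc_\mu F+\Gamma_\mu(F,F)+Q(F,F,F),\qquad\Lc_\mu F=n_\mu L_\mu(F/n_\mu),
\end{equation}
with bounded symmetric multilinear maps on $X$. The maps $\Lc_\mu$ and $\Gamma_\mu$ are polynomials in $n_\mu-n\in X$, hence smooth in $\mu$.

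\begin{proposition}[Local theory]\label{prop:LWP}
Let $s\ge2$ be an integer and $\fin\in n+X^s$. Then \eqref{eq:WKE} has a unique maximal solution in $n+C([0,T_\eps);X^s)$. If $T_\eps<\infty$, then $\|f^\eps-n\|_{L^\infty(\T^3;X)}$ is unbounded on $[0,T_\eps)$. The integral $\iint(f^\eps-n)\dd k\dd x$ is conserved, and nonnegativity is propagated. The same holds without the transport term.
\end{proposition}

\begin{proof}
The group $e^{-tk\cdot\nabla_x}$ is strongly continuous and unitary on $X^s$, and preserves the integral. Since $H^s(\T^3)$ is an algebra, the maps in \eqref{eq:taylor} are bounded on $X^s$. The Gagliardo-Nirenberg inequalities, which hold for Hilbert-valued functions, give
\[
\|\Cc(n+F)\|_{X^s}\lesssim(1+\|F\|_{L^\infty(\T^3;X)})^2\|F\|_{X^s}.
\]
Picard iteration in Duhamel's formula, Gr\"onwall's inequality and \eqref{eq:weak} prove everything except the claim on the sign.

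For the sign we argue as in \cite{EM26}. Write $f=f_+-f_-$ and note that $|f_+-n|\le|f-n|$. Where $f(k)\le0$, only the first term of $q(f_+)$ survives, so $\Cc(f_+)f_-\ge0$. Differentiating along characteristics, on compact time intervals we get
\[
\frac\eps2\frac{\rm d}{{\rm d}t}\|f_-\|_{X^0}^2\le\langle\Cc(f_+)-\Cc(f),f_-\rangle_{X^0}\le C\|f_-\|_{X^0}^2 .
\]
Hence $f_-$ remains zero if it is zero initially.
\end{proof}

\section{Relaxation of Bounded Homogeneous Solutions}\label{sec:hom}

\begin{proof}[Proof of Theorem \ref{thm:hom}]
Let $f(\tau)=n(1+g(\tau))\ge0$ solve $\partial_\tau f=\Cc(f)$ with $\|g(\tau)\|\le M$. The solution is global, and $\rho[f]$ is constant by \eqref{eq:weak}. In Steps 1--3, constants may depend on $M$.

\underline{Step 1: A lower bound.} Write $\Cc(f)=\int f_1f_2f_3\dd\sigma-\gamma f$. By \eqref{eq:exp},
\[
\gamma=-\sum_{S\ni0}\int c_S\prod_{j\in S\setminus\{0\}}g(k_j)\dd\sigma .
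\]
Proposition \ref{prop:multi} shows that multiplication by $\gamma$ is bounded on $L^2$, so $\|\gamma\|_{L^\infty}\lesssim1$.

The set $E_0=\{f<n/2\}$ has measure at most $4M^2$. Fix $k$, let $R=R_0(1+|k|)$ with $R_0\ge1$, and consider the region $R\le|u|,|v|\le2R$. Its $\sigma$-measure is $18\pi^2R^4$. Under the restriction of $\sigma$ to this region, each of $k_1,k_2,k_3$ has density at most $3\pi R$. So the part where one of them lies in $E_0$ has measure at most $36\pi M^2R$, which is less than half of the total if $R_0=R_0(M)$ is large. On the remaining part, $f_1f_2f_3\gtrsim R^{-6}$. Consequently $\partial_\tau f\ge cn-Cf$, and
\begin{equation}\label{eq:lower}
f(\tau)\gtrsim n\qquad\text{for all }\tau\ge1 .
\end{equation}

\underline{Step 2: The limit.} For $m>0$ let
\begin{equation}\label{eq:H}
H_m(f)=\int\Big(\frac f{n_m}-1-\log\frac f{n_m}\Big)\dd k\ge0 .
\end{equation}
By \eqref{eq:lower}, this is finite and differentiable along the solution for $\tau\ge1$, and $h=n/f-1$ is bounded in $L^2$. We apply \eqref{eq:weak} with $\psi=1/n_m-1/f$ and use $q(f)=f_0f_1f_2f_3[1/f]$. Since $[1/f]=[h/n]$, \eqref{eq:lower} and Proposition \ref{prop:gap} give
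\[
-\frac{\rm d}{{\rm d}\tau}H_m(f)=\frac14\iint f_0f_1f_2f_3\,[1/f]^2\dd\sigma\dd k\gtrsim\langle-L_1h,h\rangle\ge\lambda\|h-\Pi_1h\|^2 .
\]
Hence there are $\tau_j\to\infty$ and $m\in\R$ such that $h(\tau_j)\to(m-1)n$ in $L^2$ and a.e. This means that $1/f(\tau_j)\to|k|^2+m$ a.e., so $m\ge0$. By Fatou's lemma $n_m-n\in X$, which excludes $m=0$. Being bounded and a.e.\ convergent, $f(\tau_j)-n_m$ tends to $0$ weakly in $X$. Therefore $\rho[f]=\sqrt m>0$.

By \eqref{eq:scale} we may now assume that $m=1$. Then $h(\tau_j)\to0$ in $L^2$, and $\langle g(\tau),n\rangle=0$ for all $\tau$. Since $g-\log(1+g)\le g^2/(1+g)=-gh$, we have $H_1(f(\tau_j))\to0$. By monotonicity, $H_1(f(\tau))\to0$ as $\tau\to\infty$.

\underline{Step 3: Strong convergence.} Let $E=\{g(\tau)>1\}$. Then $|E|+\|g\one_{E^c}\|^2\lesssim H_1(f)\to0$. In the terms of \eqref{eq:exp} with $|S|\ge2$, split each factor as $g\one_E+g\one_{E^c}$. The first part of Proposition \ref{prop:multi} applies to the products containing $g\one_{E^c}$, and the second part to the others. All of them have norm $o(1)\|g\|$. Thus
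\begin{equation}\label{eq:homdecay}
\frac12\frac{\rm d}{{\rm d}\tau}\|g\|^2\le-(\lambda-o(1))\|g\|^2\qquad\text{as }\tau\to\infty,
\end{equation}
and $g(\tau)\to0$ in $L^2$.

\underline{Step 4: Openness and uniformity.} For any solution with $\rho[f]=1$ and $\|g\|\le1$, inequality \eqref{eq:homdecay} holds with $C\|g\|$ in place of $o(1)$. So small perturbations with $\rho[f]=1$ decay like $e^{-\lambda\tau/2}$. By scaling and the continuity of $\rho[\cdot]$, each $n_m$, $m>0$, has a neighbourhood on which the estimate of the theorem holds with a uniform constant. An orbit issued from $\Bc$ enters such a neighbourhood in finite time. By continuous dependence, so do all nearby orbits.
\end{proof}

\section{The Limit Equation and the Approximate Solution}\label{sec:app}

\subsection{The fractional porous medium equation}
On the whole space, smoothness of positive solutions is proved in \cite{VPQR}. We give a proof on the torus by the method of Kiselev, Nazarov and Volberg.

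\begin{proposition}\label{prop:PME}
Let $\rho^{\rm in}\in C^\infty(\T^3)$ be positive, with average $\rho_\infty$. Then \eqref{eq:PME} has a unique global smooth positive solution. It takes values in $[\min\rho^{\rm in},\max\rho^{\rm in}]$, and $\|\rho(t)-\rho_\infty\|_{H^j}\le C_je^{-c_0t}$ for every $j$, with $c_0=\kappa\min\rho^{\rm in}$.
\end{proposition}

\begin{proof}
The function $\mu=\rho^2$ solves $\partial_t\mu+\mathsf c\Lambda\mu=0$ with $\mathsf c=2\kappa\sqrt\mu$. Local existence and continuation follow in the standard way from the energy inequality \eqref{eq:PMEen} below. The range is preserved by the maximum principle. Uniqueness holds because the $\dot H^{-1/2}$ distance between two positive solutions with the same average is nonincreasing. It remains to prove the a priori bounds.

\underline{Step 1: Lipschitz bound.} For small $\delta>0$ let $\omega$ be the continuous function with $\omega(d)=d-d^{3/2}$ for $d\le\delta$ and $\omega'(d)=\delta^2/d$ for $d>\delta$. It is increasing, concave and unbounded. We view $\mu$ as a periodic function on $\R^3$. After the rescaling $\mu(t/B,x/B)$ with $B$ large, which preserves the equation and the range, we have $|\mu(x)-\mu(y)|<\omega(|x-y|)$ for $x\ne y$ at $t=0$.

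We use two facts from \cite{KNV} (see \cite{Kis} for any dimension). If this strict inequality ever fails, there are a first time and points $x,y$ with $d=|x-y|>0$ and $\mu(x)-\mu(y)=\omega(d)$. At such points,
\begin{align*}
\Lambda\mu(x)-\Lambda\mu(y)\ge\mathcal D(d):={}&\frac1\pi\int_0^{d/2}\frac{2\omega(d)-\omega(d+2r)-\omega(d-2r)}{r^2}\dd r\\
&+\frac1\pi\int_{d/2}^\infty\frac{2\omega(d)-\omega(2r+d)+\omega(2r-d)}{r^2}\dd r ,
\end{align*}
and both integrands are nonnegative.

At these points we also have $\mu(x+h)-\mu(x)\le\omega(|x-y+h|)-\omega(d)$. By concavity, $\mu(x+h)+\mu(x-h)-2\mu(x)$ is at most $\omega'(d)|h|^2/d$, where $\omega'$ is the left derivative. It is also at most $2(\omega(d+|h|)-\omega(d))$. We integrate against $|h|^{-4}\dd h$, using the first bound for $|h|\le d$ and the second for $|h|>d$, and find
\[
-\Lambda\mu(x)\lesssim\Omega(d):=\omega'(d)+\int_d^\infty\frac{\omega'(r)}r\dd r .
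\]
Since $0\le\mathsf c(x)-\mathsf c(y)\lesssim\omega(d)$, it follows that
\[
\partial_t(\mu(x)-\mu(y))=-\mathsf c(y)\big(\Lambda\mu(x)-\Lambda\mu(y)\big)-\big(\mathsf c(x)-\mathsf c(y)\big)\Lambda\mu(x)\le-c\,\mathcal D(d)+C\omega(d)\Omega(d),
\]
with $c,C$ depending only on the range of $\mu$.

If $d\le\delta$, the first integral gives $\mathcal D\ge\frac3{4\pi}\sqrt d$, while $\omega\Omega\le d(2+\log(\delta/d))\le2\sqrt{\delta d}$. If $d>\delta$ and $r\ge d$, then $\omega(2r+d)-\omega(2r-d)\le\delta^2\log3\le\omega(d)$. So $\mathcal D\ge\omega(d)/(\pi d)$, while $\Omega=2\delta^2/d$. For small $\delta$ the time derivative is negative in both cases, a contradiction. Thus $\|\nabla\mu\|_{L^\infty}$ is bounded uniformly in time.

\underline{Step 2: Higher norms and decay.} The kernel representation of $\Lambda$ gives
\[
\int\mathsf c\,\phi\Lambda\phi\ge(\min\mathsf c)\|\Lambda^{1/2}\phi\|_{L^2}^2+\frac12\int\phi^2\Lambda\mathsf c .
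\]
Apply this to $\phi=\partial^\alpha\mu$, $|\alpha|\le j$, with $j\ge3$, and let $y=\|\mu\|_{H^j}$. Moser's commutator estimate yields
\begin{equation}\label{eq:PMEen}
\frac{\rm d}{{\rm d}t}y^2+c\|\mu\|_{H^{j+1/2}}^2\lesssim\big(1+\|\nabla\mu\|_{L^\infty}+\|\Lambda\mu\|_{L^\infty}+\|\Lambda\mathsf c\|_{L^\infty}\big)y^2 .
\end{equation}
By Step 1 and the logarithmic Sobolev bound for Riesz transforms, the right-hand side is $O(y^2\log(e+y))$. By interpolation with the bounded $L^2$ norm, $\|\mu\|_{H^{j+1/2}}^2\gtrsim y^{2+1/j}$. So $y$ is bounded uniformly in time and the solution is global. Finally,
\[
\frac12\frac{\rm d}{{\rm d}t}\|\rho-\rho_\infty\|_{L^2}^2\le-2c_0\|\Lambda^{1/2}\rho\|_{L^2}^2\le-2c_0\|\rho-\rho_\infty\|_{L^2}^2 ,
\]
and we interpolate between $L^2$ and $H^{2j}$.
\end{proof}

\subsection{The corrector}

\begin{proof}[Proof of Proposition \ref{prop:cell}]
Put $z_\eta=y-n_0\one_{|k|>1}$. Then \eqref{eq:cell} becomes
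\[
(i\eta\cdot k-L_0)y=-i(\eta\cdot k)n_0\one_{|k|\le1}-L_0(n_0\one_{|k|>1}),
\]
and the right-hand side belongs to $L^2$. On the domain $\{y\in L^2:(\eta\cdot k)y\in L^2\}$ the operator $i\eta\cdot k-L_0$ is closed. By Proposition \ref{prop:gap}, both it and its adjoint are bounded below by $\lambda$. So it is bijective, which gives existence and uniqueness.

By uniqueness and \eqref{eq:scale}, $z_{\ell\eta}=S_\ell z_\eta$, and $z_{O\eta}(Ok)=z_\eta(k)$ for every orthogonal matrix $O$. Hence $\langle-L_0z_\eta,z_\eta\rangle$ is a constant multiple of $|\eta|$. The constant is positive since $z_\eta\ne0$ for $\eta\ne0$.
\end{proof}

\begin{lemma}\label{lem:z}
We have $\|z_\eta\|\lesssim|\eta|^{1/2}$ and
\begin{equation}\label{eq:zmass}
\langle L_0z_\eta,n\rangle=2\pi^2\kappa|\eta|+O(|\eta|^{3/2}).
\end{equation}
For a compact interval $I\subset(0,\infty)$, the function
$\vartheta(\eta)=|\eta|^{-1/2}\sup_{\mu\in I}\|nL_0z_\eta-\Lc_\mu(nz_\eta)\|_X$
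is bounded and tends to $0$ as $\eta\to0$.
\end{lemma}

\begin{proof}
The first bound follows by scaling. Since $n_0-n=nn_0$ and $|k|nn_0\in L^2$, equation \eqref{eq:cell} reads
\[
i(\eta\cdot k)(n+z_\eta)=L_0z_\eta-i(\eta\cdot k)nn_0\in L^2 .
\]
We pair this with $n+z_\eta\in L^2$ and take real parts. The left-hand side disappears, and
\[
\operatorname{Re}\langle L_0z_\eta,n\rangle=\langle-L_0z_\eta,z_\eta\rangle+\operatorname{Re}\langle i(\eta\cdot k)nn_0,z_\eta\rangle=2\pi^2\kappa|\eta|+O(|\eta|^{3/2}).
\]
By uniqueness, $\overline{z_\eta(k)}=z_{-\eta}(k)=z_\eta(-k)$. So $\langle L_0z_\eta,n\rangle$ is real, and \eqref{eq:zmass} follows.

Let $e$ be a fixed unit vector. By \eqref{eq:scale} and rotation invariance,
\[
\vartheta(\eta)=\sup_{\mu\in I}\big\|L_0z_e-\zeta^{-1}L_{\mu|\eta|^2}(\zeta z_e)\big\|,\qquad\zeta(k)=\frac{|k|^2+\mu|\eta|^2}{|k|^2+|\eta|^2}.
\]
Along any sequence with $\eta\to0$ and $\mu\in I$, the multipliers $\zeta^{\pm1}$ converge boundedly to $1$. The last claim now follows from Lemma \ref{lem:L}.
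\end{proof}

\subsection{The residual}
From now on we fix an integer $s\ge3$ and a solution $\rho$ given by Proposition \ref{prop:PME}. Constants may depend on both. We write
\[
\bar\mu=\rho^2=\sum_{\xi\in\mathbb Z^3}\widehat\mu(t,\xi)e^{i\xi\cdot x},\qquad\mu_\infty=\rho_\infty^2,\qquad b(t)=\|\bar\mu(t)-\mu_\infty\|_{H^{2s+4}}\le b_*e^{-c_0t},
\]
where we take $b_*=0$ if $\rho$ is constant. Let $\Tc=\partial_t+k\cdot\nabla_x$, and define the real functions
\[
W=-n\sum_{\xi\ne0}\widehat\mu(t,\xi)\,z_{\eps\xi}\,e^{i\xi\cdot x},\qquad f^{\rm app}=n_{\bar\mu}+W,\qquad\Rc=\Tc f^{\rm app}-\frac1\eps\Cc(f^{\rm app}).
\]
By Lemma \ref{lem:z} and \eqref{eq:PME},
\begin{equation}\label{eq:W}
\|W\|_{X^{2s}}+\|\partial_tW\|_{X^s}\lesssim\sqrt\eps\,b(t),\qquad\int_{\T^3}W\dd x=0 .
\end{equation}

\begin{proposition}\label{prop:res}
We have $\Rc\in C([0,\infty);X^s)$. There are bounded numbers $\delta_\eps\ge\sqrt\eps$, tending to $0$ with $\eps$, such that
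\[
r(t):=\sqrt\eps\,\|\Rc(t)\|_{X^s}+\Big\|\int\Rc(t)\dd k\Big\|_{H^s}\le\delta_\eps\,b(t)\qquad\text{for all }t\ge0 .
\]
\end{proposition}

\begin{proof}
Equation \eqref{eq:cell} gives $k\cdot\nabla_xW=\eps^{-1}nL_0(W/n)+nn_0\,k\cdot\nabla\bar\mu$. Therefore $\Rc=\Rc_1+\Rc_2$, with
\begin{align*}
\Rc_1&=-n_{\bar\mu}^2\partial_t\bar\mu+\partial_tW+(nn_0-n_{\bar\mu}^2)\,k\cdot\nabla\bar\mu-\frac1\eps\big(\Gamma_{\bar\mu}(W,W)+Q(W,W,W)\big),\\
\Rc_2&=\frac1\eps\big(nL_0(W/n)-\Lc_{\bar\mu}W\big).
\end{align*}
The function $k(nn_0-n_{\bar\mu}^2)$ is $O(|k|^{-1})$ at the origin and $O(|k|^{-5})$ at infinity. So it belongs to $X$, as do its derivatives in $\bar\mu$. By \eqref{eq:W}, $\|\Rc_1\|_{X^s}\lesssim b$ and $\sqrt\eps\|\Rc_2\|_{X^{2s}}\lesssim b$. Lemma \ref{lem:z} and dominated convergence give
\[
\sqrt\eps\,\|\Rc_2\|_{X^0}\lesssim\sum_{\xi\ne0}|\widehat\mu(t,\xi)|\,|\xi|^{1/2}\vartheta(\eps\xi)\lesssim b(t)\sum_{\xi\ne0}|\xi|^{-4}\vartheta(\eps\xi)=o(1)\,b(t).
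\]
By interpolation, $\sqrt\eps\|\Rc_2\|_{X^s}=o(1)\,b(t)$, uniformly in $t$.

We now integrate in $k$. The third term of $\Rc_1$ is odd. The terms containing $\Lc_{\bar\mu}$, $\Gamma_{\bar\mu}$ and $Q$ add up to $-\eps^{-1}\Cc(f^{\rm app})$, whose integral vanishes. By \eqref{eq:rho}, \eqref{eq:zmass} and \eqref{eq:W},
\begin{align*}
\int\Rc\dd k&=-2\pi^2\partial_t\rho+\int\partial_tW\dd k-\frac1\eps\sum_{\xi\ne0}\widehat\mu(t,\xi)\langle L_0z_{\eps\xi},n\rangle e^{i\xi\cdot x}\\
&=-2\pi^2\big(\partial_t\rho+\kappa\Lambda\bar\mu\big)+O_{H^s}(\sqrt\eps\,b).
\end{align*}
The first term vanishes by \eqref{eq:PME}.
\end{proof}

\section{Nonlinear Global Well-Posedness and the Hydrodynamic Limit}\label{sec:GWP}

\subsection{Stability uniformly in the Knudsen number}

\begin{proposition}\label{prop:stab}
There are $\delta_0,c,C>0$, depending only on $s$ and $\rho$, with the following property. Let $\eps\in(0,1]$ and $t_0\ge0$. Let $f$ be the maximal solution of the equation in \eqref{eq:WKE} with datum $f(t_0)\in n+X^s$, and let $V=f-f^{\rm app}$. If
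\[
\iint V(t_0)\dd k\dd x=0\qquad\text{and}\qquad\|V(t_0)\|_{X^s}+\delta_\eps b_*\le\delta_0,
\]
then $f$ exists for all $t\ge t_0$, and
\[
\|V(t)\|_{X^s}\le Ce^{-c(t-t_0)}\big(\|V(t_0)\|_{X^s}+\delta_\eps b_*\big).
\]
\end{proposition}

\begin{proof}
We work on an interval $[t_0,t_1]$ on which $\|V\|_{X^s}\le\delta_1$, where $\delta_1$ is small. The constants below do not depend on $\delta_1$, $t_0$ or $t_1$. Let $\chi=\one_{|k|\le1/\eps}$. We shall use
\begin{equation}\label{eq:chi}
\|(1-\chi)n\|\lesssim\eps^{1/2},\qquad\|\chi|k|n\|\lesssim\eps^{-1/2},\qquad\|\chi|k|^2n\|\lesssim\eps^{-3/2}.
\end{equation}

\underline{Step 1: Modulation.} On a compact subinterval of $(0,\infty)$, the derivative of $m\mapsto\int\chi n_m\dd k$ is negative and bounded away from zero, and all derivatives of positive order are bounded, uniformly in $\eps$. So there is a unique small function $a(t,x)$ such that
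\begin{equation}\label{eq:mod}
V=n_\mu-n_{\bar\mu}+G,\qquad\mu=\bar\mu+a,\qquad\int\chi G\dd k=0 .
\end{equation}
It has the form $a=\Psi_\eps(\bar\mu,\int\chi V\dd k)$, where $\Psi_\eps$ is smooth uniformly in $\eps$ and $\Psi_\eps(\cdot,0)=0$. Note that $n_\mu-n_{\bar\mu}=-a\,n_\mu n_{\bar\mu}$. We set
\[
A=\|a\|_{H^s},\qquad D=\eps^{-1/2}\|G\|_{X^s},\qquad Y=A+\|G\|_{X^s},\qquad P=D+bA+r .
\]
Then $Y\sim\|V\|_{X^s}$ and $A\le Y\le A+D$. We may assume $Y\le1$.

The equation for $V$ is
\begin{equation}\label{eq:V}
\Tc V=\frac1\eps Z-\Rc,\qquad Z=\Cc(n_\mu+W+G)-\Cc(n_{\bar\mu}+W),\qquad\int Z\dd k=0 .
\end{equation}
We expand the two terms of $Z$ by \eqref{eq:taylor}, at $n_\mu$ and at $n_{\bar\mu}$ respectively. Apart from $\Lc_\mu G$, $(\Lc_\mu-\Lc_{\bar\mu})W$ and $(\Gamma_\mu-\Gamma_{\bar\mu})(W,W)$, every term contains a factor $G$ and a further factor $W$ or $G$. Hence
\begin{equation}\label{eq:Z}
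\|Z-\Lc_\mu G\|_{X^s}\lesssim(\sqrt\eps\,b+Y)\|G\|_{X^s}+\sqrt\eps\,bA,\qquad\|Z\|_{X^s}\lesssim\sqrt\eps\,P .
\end{equation}
Now integrate \eqref{eq:V} against $\chi$. As $n_\mu-n_{\bar\mu}$ is even in $k$,
\[
\partial_t\int\chi V\dd k=-\nabla\cdot\int\chi kG\dd k-\frac1\eps\int(1-\chi)Z\dd k-\int\Rc\dd k+\int(1-\chi)\Rc\dd k .
\]
By \eqref{eq:chi} and \eqref{eq:Z}, each term on the right is $O(P)$ in $H^{s-1}$. The contribution of $\partial_t\bar\mu$ to $\partial_ta$ is $O(bA)$, because $\Psi_\eps(\cdot,0)=0$. Therefore $a\in C_tH^s\cap C^1_tH^{s-1}$ and
\begin{equation}\label{eq:at}
\|\partial_ta\|_{H^{s-1}}\lesssim P .
\end{equation}

\underline{Step 2: Good unknowns.} For spatial derivatives of order $|\alpha|\le s$, we write
\[
\partial^\alpha V=V_\alpha+K_\alpha,\qquad V_\alpha=-n_\mu^2\,\partial^\alpha a+\partial^\alpha G .
\]
Integrating $V_\alpha$ against $\chi$ recovers $\partial^\alpha a$. Thus
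\begin{equation}\label{eq:equiv}
\|V_\alpha/n_\mu\|_{L^2_{x,k}}\sim\|\partial^\alpha a\|_{L^2}+\|\partial^\alpha G\|_{X^0}.
\end{equation}
We claim that
\begin{equation}\label{eq:K}
\|\Tc K_\alpha\|_{X^0}\lesssim(b+A)(A+P).
\end{equation}
Indeed, $K_0=-a^2n_\mu^2n_{\bar\mu}$, and for $\alpha\ne0$ the chain rule gives
\[
K_\alpha=(n_{\bar\mu}^2-n_\mu^2)\partial^\alpha\bar\mu+\sum_{j\ge2}\ \sum_{\substack{\beta_1+\dots+\beta_j=\alpha\\ \beta_i\ne0}}c_{\beta_1,\dots,\beta_j}\Big(n_\mu^{j+1}\prod_i\partial^{\beta_i}\mu-n_{\bar\mu}^{j+1}\prod_i\partial^{\beta_i}\bar\mu\Big).
\]
So $K_\alpha$ is a finite linear combination of terms $n_\mu^pn_{\bar\mu}^{p'}\,\mathsf m(t,x)$ with $p+p'\ge3$. Here $\mathsf m$ is a product of at least two factors, of total order at most $s$. Each factor is either $\partial^\beta a$ with $|\beta|\le s-1$, or $\partial^\beta\bar\mu$ with $\beta\ne0$, and at least one is of the first kind.

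In a first derivative of $\mathsf m$ in $t$ or $x$, the factors involving $a$ can be written as $\prod_i\partial^{\gamma_i}\phi_i$, where $\phi_i\in\{a,\nabla a,\partial_ta\}$ and $\sum_i|\gamma_i|\le s-1$. As $s-1\ge2$, Moser's product inequality bounds such a product in $L^2$ by $C\prod_i\|\phi_i\|_{H^{s-1}}$. The factors involving $\bar\mu$ are $O(b)$ in $L^\infty$. With \eqref{eq:at}, this gives
\[
\|\mathsf m\|_{H^1}\lesssim(b+A)A,\qquad\|\partial_t\mathsf m\|_{L^2}\lesssim(b+A)(A+P).
\]
Moreover $|\Tc(n_\mu^pn_{\bar\mu}^{p'})|\lesssim(1+P)n^3$, and $(1+|k|)n^3\in X$. This proves \eqref{eq:K}.

\underline{Step 3: The energy inequality.} The function $h_\alpha=V_\alpha/n_\mu$ solves
\[
\Tc h_\alpha=\frac1{n_\mu}\Big(\frac1\eps\partial^\alpha Z-\partial^\alpha\Rc-\Tc K_\alpha\Big)+(n_\mu\Tc\mu)\,h_\alpha .
\]
Since $|k|n_\mu$ is bounded and $H^{s-1}\subset L^\infty$, we have $|n_\mu\Tc\mu|\lesssim b+A+P$. The right-hand side lies in $C_tL^2_{x,k}$, so Duhamel's formula justifies the energy identity
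\begin{align*}
\frac12\frac{\rm d}{{\rm d}t}\|h_\alpha\|_{L^2_{x,k}}^2={}&\iint\Big(\frac1\eps\partial^\alpha Z-\partial^\alpha\Rc\Big)\Big(-\partial^\alpha a+\frac{\partial^\alpha G}{n_\mu^2}\Big)\dd k\dd x\\
&+O\big((b+A)(A+P)Y+(b+A+P)Y^2\big).
\end{align*}
The product of $\partial^\alpha Z$ with $\partial^\alpha a$ integrates to zero by \eqref{eq:V}. The terms containing $\Rc$ are $O(r(A+D))$, by the definition of $r$. In the remaining term we write
\[
\partial^\alpha Z=\Lc_\mu\partial^\alpha G+\big(\partial^\alpha(\Lc_\mu G)-\Lc_\mu\partial^\alpha G\big)+\partial^\alpha(Z-\Lc_\mu G).
\]

If $F\in X$ and $\int\chi F\dd k=0$, then $|\varsigma|\int\chi n_\mu^2\dd k\lesssim\|F-\varsigma n_\mu^2\|_X$ for every $\varsigma\in\R$, and so $\|F\|_X\lesssim\|F-\varsigma n_\mu^2\|_X$. Proposition \ref{prop:gap}, applied at each $x$ with $F=\partial^\alpha G$, therefore gives
\[
\iint(\Lc_\mu\partial^\alpha G)\frac{\partial^\alpha G}{n_\mu^2}\dd k\dd x\le-c\|\partial^\alpha G\|_{X^0}^2 .
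\]
Splitting $\Lc_\mu=\Lc_{\bar\mu}+(\Lc_\mu-\Lc_{\bar\mu})$, we bound the commutator by
\[
\|\partial^\alpha(\Lc_\mu G)-\Lc_\mu\partial^\alpha G\|_{X^0}\lesssim\sum_{|\beta|<|\alpha|}\|\partial^\beta G\|_{X^0}+A\|G\|_{X^s}.
\]
The last part of $\partial^\alpha Z$ is estimated by \eqref{eq:Z}.

Let $\Ec_0=\frac12\sum_{|\alpha|\le s}\theta^{|\alpha|}\|h_\alpha\|_{L^2_{x,k}}^2$ with $0<\theta<1$. For $|\beta|<|\alpha|$ we have $\theta^{|\alpha|}\le\theta^{1/2}\theta^{(|\alpha|+|\beta|)/2}$. So the lower order part of the commutators is absorbed by the dissipation once $\theta$ is fixed small enough. Then $\Ec_0\sim Y^2$ by \eqref{eq:equiv}. Collecting the terms, and using $b\lesssim1$ and $A\le Y\le\min(1,A+D)$, we arrive at
\begin{equation}\label{eq:E0}
\Ec_0'+cD^2\lesssim\mathrm{Err}:=(\sqrt\eps\,b+Y)(A+D)^2+(bY+r)(A+D).
\end{equation}

\underline{Step 4: Damping of the chemical potential.} Let $J=\eps\int\chi kV\dd k=\eps\int\chi kG\dd k$. By \eqref{eq:chi}, $\|J\|_{H^s}\lesssim\eps D\le Y$. Integrating \eqref{eq:V} against $\eps\chi k$ gives
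\[
\partial_tJ-\nabla\big(\ell(\mu,\bar\mu)\,a\big)=-\eps\,\nabla\cdot\int\chi\,k\otimes k\,G\dd k+\int\chi kZ\dd k-\eps\int\chi k\Rc\dd k,
\]
where $\ell(m,m')=\frac\eps3\int\chi|k|^2n_mn_{m'}\dd k$. By \eqref{eq:chi} and \eqref{eq:Z}, the right-hand side is $O(P)$ in $H^{s-1}$. On compact sets the function $\ell$ is smooth and bounded below by a positive constant, uniformly in $\eps$. In particular $\|\ell(\mu,\bar\mu)-\ell(\mu_\infty,\mu_\infty)\|_{H^s}\lesssim b+A$.

The functional $\Ec_1=-\langle J,\nabla a\rangle_{H^{s-1}}$ satisfies $|\Ec_1|\lesssim Y^2$ and, by \eqref{eq:at},
\begin{align*}
\Ec_1'&=-\langle\partial_tJ,\nabla a\rangle_{H^{s-1}}+\langle\nabla\cdot J,\partial_ta\rangle_{H^{s-1}}\\
&\le-c\|\nabla a\|_{H^{s-1}}^2+C(b+A)A^2+CP(A+D).
\end{align*}

It remains to control the average of $a$. The integrals of $f-n$ and of $f^{\rm app}-n$ are constant in time, so $\iint V\dd k\dd x=0$. By \eqref{eq:rho} and \eqref{eq:mod}, this reads
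\[
2\pi^2\int_{\T^3}\frac a{\sqrt\mu+\sqrt{\bar\mu}}\dd x=\iint G\dd k\dd x .
\]
The weight is bounded above and below. Poincar\'e's inequality then gives $A\lesssim\|\nabla a\|_{H^{s-1}}+D$, and therefore
\begin{equation}\label{eq:E1}
\Ec_1'+cA^2\lesssim D^2+\mathrm{Err}.
\end{equation}

\underline{Step 5: Conclusion.} For a small fixed $\theta'>0$, the functional $\Ec=\Ec_0+\theta'\Ec_1$ is comparable to $Y^2$. By \eqref{eq:E0} and \eqref{eq:E1}, $\Ec'+c(A+D)^2\lesssim\mathrm{Err}$. Since $\sqrt\eps\,b+Y\lesssim\delta_0+\delta_1$, the first part of $\mathrm{Err}$ is absorbed when $\delta_0\le\delta_1$ and $\delta_1$ is small. We apply Young's inequality to the second part and obtain, for some $0<c<c_0$,
\[
\Ec'+2c\,\Ec\le Cb^2\Ec+C\delta_\eps^2b^2 .
\]
As $b\le b_*e^{-c_0t}$, Gr\"onwall's inequality gives the stated estimate on $[t_0,t_1]$. If $C\delta_0\le\delta_1/2$, it improves the assumption $\|V\|_{X^s}\le\delta_1$. By continuity and Proposition \ref{prop:LWP}, the solution is global and the estimate holds for all $t\ge t_0$.
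\end{proof}

\subsection{The initial layer and the proof of the main theorem}

\begin{lemma}\label{lem:layer}
Let $0\le\fin\in n+C^\infty(\T^3;X)$.
\begin{itemize}
\item[(i)] If the homogeneous solution $\Phi_\tau\fin$ exists in $n+X^s$ on $[0,\tau_1]$, then $T_\eps>\eps\tau_1$ for small $\eps$, and $\sup_{\tau\le\tau_1}\|f^\eps(\eps\tau)-\Phi_\tau\fin\|_{X^s}\to0$.
\item[(ii)] If $\fin(x,\cdot)\in\Bc$ for all $x$, then $F^{\rm lay}$ has zero integral in $k$, and $\|F^{\rm lay}(\tau)\|_{X^s}\lesssim e^{-\lambda\tau/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) In the variable $\tau=t/\eps$, Duhamel's formula for $f^\eps$ involves the nonlinearity $\Cc$ and the unitary group $e^{-\eps\tau k\cdot\nabla_x}$. This group tends to the identity, uniformly for $\tau\le\tau_1$ and on compact subsets of $X^s$. So $\Phi_\tau\fin$ satisfies the same formula up to an error $o(1)$ in $C([0,\tau_1];X^s)$. Since $\Cc$ is Lipschitz on bounded sets, Gr\"onwall's inequality gives the claim.

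(ii) Write $F=F^{\rm lay}$ and $m=(\rho^{\rm in})^2$. The function $F$ is smooth in $x$, by smooth dependence for ordinary differential equations. Its integral in $k$ vanishes by \eqref{eq:weak}. By Theorem \ref{thm:hom} and the compactness of $\T^3$, we have $\|F\|_X\lesssim e^{-\lambda\tau/2}$ uniformly in $x$.

Suppose that this bound holds for all derivatives of order less than $|\alpha|$. Differentiating $\partial_\tau F=\Cc(n_m+F)$ and using \eqref{eq:taylor}, we get
\[
\|\partial_\tau\partial^\alpha F-\Lc_m\partial^\alpha F\|_X\lesssim e^{-\lambda\tau/2}\big(1+\|\partial^\alpha F\|_X\big).
\]
Since $\int\partial^\alpha F\dd k=0$, the function $\partial^\alpha F/n_m$ is orthogonal to $n_m$. Proposition \ref{prop:gap} and Gr\"onwall's inequality give $\|\partial^\alpha F\|_X\lesssim e^{-\lambda\tau/2}$, uniformly in $x$. We conclude by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
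(a) Fix $\tau_1>0$ and let $t_0=\eps\tau_1$. By Lemma \ref{lem:layer} and \eqref{eq:W}, $V(t_0)\to F^{\rm lay}(\tau_1)$ in $X^s$ as $\eps\to0$. Also $\iint V(t_0)\dd k\dd x=0$, because this integral is conserved and vanishes at $t=0$. So Proposition \ref{prop:stab} applies if $\tau_1$ is large and $\eps$ is then taken small.

For one such $\tau_1$, this gives global existence. It also gives \eqref{eq:decay}, by Proposition \ref{prop:PME} and \eqref{eq:W}. Nonnegativity follows from Proposition \ref{prop:LWP}.

For every large $\tau_1$, the norm in \eqref{eq:limit} tends to $0$ uniformly on $[0,t_0]$, by Lemma \ref{lem:layer}(i). For $t\ge t_0$ it is at most
\[
\|V(t)\|_{X^s}+\|W(t)\|_{X^s}+\|F^{\rm lay}(t/\eps)\|_{X^s}\le Ce^{-\lambda\tau_1/2}+o(1),
\]
with $C$ independent of $\tau_1$. Letting $\eps\to0$ and then $\tau_1\to\infty$ proves \eqref{eq:limit}.

(b) Suppose that the supremum is at most $M$ along a sequence $\eps\to0$. By Proposition \ref{prop:LWP}, $T_\eps>t_*$ along this sequence. Lemma \ref{lem:layer}(i) then gives $\|\Phi_\tau\fin-n\|_{L^\infty(\T^3;X)}\le M$ on the whole lifespan of the homogeneous solution in $n+X^s$. By Proposition \ref{prop:LWP} that lifespan is infinite. Hence $\fin(x,\cdot)\in\Bc$ for every $x$, contrary to the hypothesis. The assertion about $\min\rho^{\rm in}\le0$ follows from Theorem \ref{thm:hom}.
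\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Part (i) is Theorem \ref{thm:main}(a) with $F^{\rm lay}=0$. Part (ii) is Proposition \ref{prop:stab} with $t_0=0$ and $\rho\equiv\sqrt\mu$, for which $W=0$ and $b_*=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Amp} I. Ampatzoglou, \emph{Global well-posedness and stability of the inhomogeneous kinetic wave equation near vacuum}, Kinet. Relat. Models (2024).

\bibitem{AL} I. Ampatzoglou and T. L\'eger, \emph{Scattering theory for the inhomogeneous kinetic wave equation}, Comm. Math. Phys. (2025).

\bibitem{AMPT} I. Ampatzoglou, J. K. Miller, N. Pavlovi\'c and M. Taskovi\'c, \emph{Inhomogeneous wave kinetic equation and its hierarchy in polynomially weighted $L^\infty$ spaces}, Comm. Partial Differential Equations (2025).

\bibitem{BaM} C. Baranger and C. Mouhot, \emph{Explicit spectral gap estimates for the linearized Boltzmann and Landau operators with hard potentials}, Rev. Mat. Iberoam. 21 (2005).

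\bibitem{BMP} N. Ben Abdallah, A. Mellet and M. Puel, \emph{Fractional diffusion limit for collisional kinetic equations: a Hilbert expansion approach}, Kinet. Relat. Models 4 (2011).

\bibitem{BoM} \'E. Bouin and C. Mouhot, \emph{Quantitative fluid approximation in transport theory: a unified approach}, Probab. Math. Phys. 3 (2022).

\bibitem{Caf} R. E. Caflisch, \emph{The fluid dynamic limit of the nonlinear Boltzmann equation}, Comm. Pure Appl. Math. 33 (1980).

\bibitem{CPG} P. Cardoso, R. De Paula and P. Gon\c{c}alves, \emph{Derivation of the fractional porous medium equation from a microscopic dynamics}, arXiv:2205.00812.

\bibitem{DH23} Y. Deng and Z. Hani, \emph{Full derivation of the wave kinetic equation}, Invent. Math. 233 (2023).

\bibitem{DH} Y. Deng and Z. Hani, \emph{Long time justification of wave turbulence theory}, arXiv:2311.10082.

\bibitem{DV} L. Desvillettes and C. Villani, \emph{On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation}, Invent. Math. 159 (2005).

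\bibitem{EM24} M. Escobedo and A. Menegaki, \emph{Instability of singular equilibria of a wave kinetic equation}, arXiv:2406.05280.

\bibitem{EM26} M. Escobedo and A. Menegaki, \emph{Global well-posedness near Rayleigh-Jeans equilibria for the cubic NLS wave kinetic equation}, arXiv:2608.19483.

\bibitem{EV} M. Escobedo and J. J. L. Vel\'azquez, \emph{On the theory of weak turbulence for the nonlinear Schr\"odinger equation}, Mem. Amer. Math. Soc. 238 (2015).

\bibitem{GIT} P. Germain, A. D. Ionescu and M.-B. Tran, \emph{Optimal local well-posedness theory for the kinetic wave equation}, J. Funct. Anal. 279 (2020).

\bibitem{GLM} P. Germain, J. La and A. Menegaki, \emph{A review on the kinetic theory of oscillator chains}, arXiv:2606.01358.

\bibitem{Guo} Y. Guo, \emph{Boltzmann diffusive limit beyond the Navier-Stokes approximation}, Comm. Pure Appl. Math. 59 (2006).

\bibitem{Kaw} S. Kawashima, \emph{The Boltzmann equation and thirteen moments}, Japan J. Appl. Math. 7 (1990).

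\bibitem{Kis} A. Kiselev, \emph{Nonlocal maximum principles for active scalars}, Adv. Math. 227 (2011).

\bibitem{KNV} A. Kiselev, F. Nazarov and A. Volberg, \emph{Global well-posedness for the critical 2D dissipative quasi-geostrophic equation}, Invent. Math. 167 (2007).

\bibitem{LYY} T.-P. Liu, T. Yang and S.-H. Yu, \emph{Energy method for Boltzmann equation}, Phys. D 188 (2004).

\bibitem{MM} A. Mellet and S. Merino-Aceituno, \emph{Anomalous energy transport in FPU-$\beta$ chain}, J. Stat. Phys. 160 (2015).

\bibitem{MMM} A. Mellet, S. Mischler and C. Mouhot, \emph{Fractional diffusion limit for collisional kinetic equations}, Arch. Ration. Mech. Anal. 199 (2011).

\bibitem{Men} A. Menegaki, \emph{$L^2$-stability near equilibrium for the 4 waves kinetic equation}, arXiv:2210.11189.

\bibitem{MX} A. Menegaki and H. Xiang, \emph{The inhomogeneous kinetic FPUT equation near Rayleigh-Jeans equilibria}, arXiv:2610.34636.

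\bibitem{Naz} S. Nazarenko, \emph{Wave Turbulence}, Lecture Notes in Physics 825, Springer, 2011.

\bibitem{OS} D. M. Oberlin and E. M. Stein, \emph{Mapping properties of the Radon transform}, Indiana Univ. Math. J. 31 (1982).

\bibitem{PQRV} A. de Pablo, F. Quir\'os, A. Rodr\'iguez and J. L. V\'azquez, \emph{A fractional porous medium equation}, Adv. Math. 226 (2011).

\bibitem{SR} L. Saint-Raymond, \emph{Hydrodynamic Limits of the Boltzmann Equation}, Lecture Notes in Mathematics 1971, Springer, 2009.

\bibitem{VPQR} J. L. V\'azquez, A. de Pablo, F. Quir\'os and A. Rodr\'iguez, \emph{Classical solutions and higher regularity for nonlinear fractional diffusion equations}, J. Eur. Math. Soc. 19 (2017).

\end{thebibliography}

\end{document}
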